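\documentclass{article}
\usepackage{amsmath,amssymb,enumerate}
\def\R{\mathbb{R}} \def\C{\mathbb{C}} \def\Z{\mathbb{Z}}
\def\Gr{\mathrm{Gr}} \def\Ric{\mathrm{Ric}} \def\dist{\mathrm{dist}}
\def\e{\varepsilon} \def\cN{\mathcal{N}} \def\cO{\mathcal{O}} \def\cV{\mathcal{V}} \def\cS{\mathcal{S}}
\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\em Proof}\,:]}{\hfill$\Box$\endtrivlist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{Uniform Approximation by Closed Minimal Surfaces in Riemannian Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For an open and dense set of metrics of positive Ricci curvature on a closed three-manifold, every compact minimal surface with boundary is a smooth limit of pieces of closed immersed minimal surfaces. The same Runge type theorem holds in closed hyperbolic three-manifolds, and for all metrics close to a hyperbolic one. All surfaces considered are orientable.
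\end{abstract}

\section{Introduction}

Runge's theorem approximates local holomorphic functions by rational ones. L\'opez \cite{lopez} found its counterpart for minimal surfaces in $\R^3$: every compact minimal surface with boundary is a limit of pieces of complete minimal surfaces of finite total curvature. His theorem has been extended to higher codimension, to interpolation and to non-orientable surfaces \cite{al1,al2}; see also \cite{afl}. These results rest on the Weierstrass representation and on the freedom provided by the ends of the approximating surfaces.

In a closed Riemannian three-manifold $N$ the global objects are the closed minimal surfaces. For a generic metric they are isolated \cite{white}. Nevertheless, Irie, Marques and Neves \cite{imn} proved that their union is dense in $N$, and Marques, Neves and Song \cite{mns} that suitable sequences of them equidistribute. If $N$ is hyperbolic, the surfaces of Kahn and Markovi\'c \cite{km} give closed minimal surfaces whose tangent planes become dense \cite{alassal}. Lowe \cite{lowe} obtained density results for nearby metrics, following Gromov's proposal \cite{gromov} to study closed minimal surfaces as the periodic members of the space of all minimal surfaces.

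These theorems concern points and tangent planes. Local minimal surfaces, however, depend on arbitrary functions, and one would like to know which of them can be seen inside closed ones. We show that, for large classes of metrics with no symmetry or integrable structure, all of them can.

From now on $(N,g)$ is a closed, connected, oriented Riemannian three-manifold, and $\Gr(N)$ is its bundle of unoriented tangent $2$-planes. Surfaces are oriented, and they are immersed unless we say otherwise.

\begin{definition}
$(N,g)$ has the {\em Runge property} if the following holds for every compact connected surface $\Sigma$ with $\partial\Sigma\neq\emptyset$ and every minimal immersion $X:\Sigma\to N$. There are closed connected surfaces $M_n$, minimal immersions $Y_n:M_n\to N$ and embeddings $\iota_n:\Sigma\to M_n$ such that $Y_n\circ\iota_n\to X$ in $C^\infty(\Sigma,N)$.
\end{definition}

Our main results are the following.

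\begin{quote}
{\bf Theorem I (Positive curvature):} {\em The metrics with the Runge property contain a $C^\infty$-open and dense subset of the space of metrics of positive Ricci curvature on $N$.}
\end{quote}

\begin{quote}
{\bf Theorem II (Negative curvature):} {\em Let $g_0$ be a hyperbolic metric on $N$. Then every smooth metric in a $C^3$-neighborhood of $g_0$ has the Runge property.}
\end{quote}

In particular, for these metrics the closed minimal surfaces are dense in $\Gr(N)$, and in the space of $k$-jets of minimal surfaces for every $k$. The surface $\Sigma$ may be unstable, knotted or self-intersecting. The approximating surfaces are immersed, unlike those of \cite{imn,mns}, and this cannot be avoided when $\Sigma$ crosses itself.

Both theorems come from a criterion which promotes density of tangent planes to density of surfaces. Let $L=\Delta+|A|^2+\Ric(\nu,\nu)$ be the Jacobi operator of a surface with unit normal $\nu$ and second fundamental form $A$.

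\begin{definition}
A family of closed connected minimal surfaces is a {\em family of anchors} if $A$ and each of its covariant derivatives are uniformly bounded on the family, and there is $C$ such that $\sup|w|\le C\sup|Lw|$ for all smooth functions $w$ on all its members.
\end{definition}

\begin{quote}
{\bf Theorem III (Approximation Criterion):} {\em Suppose that the tangent planes of a family of anchors are dense in a non-empty open set $\cV_0\subset\Gr(N)$. If $\cV_0$ projects onto $N$, or if $\Ric>0$, then $(N,g)$ has the Runge property.}
\end{quote}

To prove it we extend $\Sigma$ to a closed non-minimal surface and replace the mean curvature by many point forces. Each force is exerted by a tiny minimal sphere with four ends, whose other three ends are attached to surfaces that are already held in place. For Theorem I the anchors themselves have to be built. They come from four minimal surfaces through one point, whose copies we connect along finite trees.

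Several ideas are borrowed. Replacing an error by many small bubbles goes back to the approximation theorems of Donaldson \cite{donaldson} and Gournay \cite{gournay}. Our necks are glued in the tradition of \cite{kap2,mpp}, and their collective effect is the one found by Cioranescu and Murat \cite{cm}. Spheres with four catenoidal ends and prescribed flux are due to Kato, Umehara and Yamada \cite{kuy}. The use of Scherk towers along an intersection curve is due to Kapouleas \cite{kap1,kap2} and Traizet \cite{traizet}; we need only a formal version, which we prove. The trees imitate Kakeya's theorem on subsums of a series and the blenders of Bonatti and D\'{\i}az \cite{bd}.

Section \ref{sec:pre} contains preliminaries and Section \ref{sec:glue} the gluing theorem. Theorems III and II are proved in Section \ref{sec:appr}, and Theorem I in Section \ref{sec:ric}.

\section{Preliminaries on minimal surfaces}\label{sec:pre}

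\subsection{Jacobi operators and changes of the metric}

We write $H$ for the trace of $A$. The normal graph of a small function $w$ has mean curvature $H+Lw+Q(w)$, where $Q$ is at least quadratic.

A compact surface is {\em nondegenerate} if $L$ has trivial kernel, with zero boundary values when there is a boundary. Dirichlet eigenvalues are strictly monotone in the domain, so a surface with boundary becomes nondegenerate after removing a suitable, arbitrarily thin collar. A closed nondegenerate surface has a symmetric Green's function $G$, normalized by $LG(\cdot,q)=2\pi\delta_q$.

On a family of anchors we also have
\begin{equation}\label{eq:anchor}
\sup|w|\le C\sup_x\|Lw\|_{L^{1.01}(B(x,1))}.
\end{equation}
Indeed, for a large constant $\Lambda$ the function $w_1=(L-\Lambda)^{-1}Lw$ obeys this bound, and $L(w-w_1)=-\Lambda w_1$. The same argument shows that, in the definition of anchors, it is enough to bound $\sup|w|$ by the $C^{0,1/2}$-norm of $Lw$.

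\begin{lemma}\label{lem:control}
Let $F_1,\dots,F_n$ be distinct, closed, connected, embedded minimal surfaces.
\begin{enumerate}[(i)]
\item Fix finitely many smooth subdomains and finite connected covers of the $F_i$, and finitely many pairs of distinct points on these covers. There are metrics arbitrarily close to $g$ for which the $F_i$ are minimal, the subdomains and covers are nondegenerate, and the Green's functions do not vanish at the given pairs.
\item Suppose that $F_1$ is nondegenerate. Every small change of the $1$-jets of $F_1$ at finitely many given points is produced by a small change of $g$, supported away from $F_2\cup\dots\cup F_n$ and depending smoothly on the change of jets.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $f_j$ be smooth, positive off $F_j$, and equal to $\dist(\cdot,F_j)^2$ near $F_j$. For the metric $e^{2cf_1\cdots f_n}g$ the surface $F_i$ is minimal, with Jacobi operator $L-4c\psi_i$, where $\psi_i=\prod_{j\ne i}f_j$ is positive almost everywhere on $F_i$. For large $c$ these operators are negative definite, so their Green's functions do not vanish. The inverses are meromorphic in $c$. Hence all requirements hold outside a discrete set of values of $c$.

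(ii) Take an open set $O\subset F_1$ away from the other surfaces and from the given points. Conformal changes near $O$ displace $F_1$, to first order, by $L^{-1}\phi$ with $\phi\in C_c^\infty(O)$ arbitrary. Suppose that a non-trivial combination of the jets vanished on all these functions. The corresponding combination of Green's functions and their derivatives would vanish on $O$, hence off its poles by unique continuation, which is impossible. Now apply the implicit function theorem.
\end{proof}

\subsection{Minimal spheres with four ends}

By a {\em four-noid} we mean a complete minimal immersion $\cN$ of a four-punctured sphere in $\R^3$ with the following properties. Its ends are embedded and catenoidal, any three of their limit normals $\nu_1,\dots,\nu_4$ are independent, and its only bounded Jacobi fields are the functions $\langle y,\nu\rangle$, $y\in\R^3$.

For real $t\neq0$, the $j$-th end of $t\cN$ is the graph over $\nu_j^\perp$ of
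\begin{equation}\label{eq:end}
t\big(a_j\log(|x|/|t|)+b_j\big)+O(t^2/|x|).
\end{equation}
Here $a_j\neq0$, and $\sum a_j\nu_j=0$ is the only linear relation among the normals. We scale $\cN$ so that $\sum a_j^2=1$.

\begin{lemma}\label{lem:noid}
There is an open, dense, rotation invariant set $\cO$ of quadruples of planes in $\R^3$, each of which equals $(\nu_j^\perp)_{j}$ for some four-noid. The four-noid can be chosen locally to depend continuously on the quadruple.
\end{lemma}
\begin{proof}
Let $P_1,P_2$ be polynomials of degree at most $3$. Put $(q_1,\dots,q_4)=(1,i,-1,q)$, $D=\prod(z-q_j)$ and
$$\Phi=\big(P_1^2-P_2^2,\;i(P_1^2+P_2^2),\;2P_1P_2\big)\,dz/D^2 .$$
The residues $R_j\in\C^3$ of $\Phi$ define a rational map $\Psi(P_1,P_2,q)=(R_j)_j$ from $\C^9$ to $\{\sum R_j=0\}\cong\C^9$. In the coordinate $\zeta=z-q_j$ we have $\Phi=(v_j\zeta^{-2}+R_j\zeta^{-1}+\cdots)d\zeta$, with $\langle v_j,v_j\rangle=\langle v_j,R_j\rangle=0$.

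Suppose that $q\ne q_1,q_2,q_3$, that $P_1,P_2$ are coprime of maximal degree $3$, and that the $R_j$ are real and non-zero. Then $X=\mathrm{Re}\int\Phi$ is a minimal immersion with catenoidal ends normal to the $R_j$. We claim that $d\Psi$ is invertible at such a point if and only if all bounded Jacobi fields of $X$ come from translations.

Take a variation with $\dot R_j=0$ for all $j$. Then $\dot v_j$ is orthogonal to $v_j$ and $R_j$, so it is a multiple of $v_j$. Hence $\langle\dot X,\nu\rangle$ is a bounded Jacobi field. If it comes from a translation, then $\dot X=\mathrm{const}+dX(V)$, where $V$ is a holomorphic vector field on the sphere with $V(q_j)=-\dot q_j$. Since $V$ has three zeros, $V=0$ and the variation is trivial.

Conversely, let $u$ be a bounded Jacobi field. The variation $u\nu$ changes the conformal structure by a Beltrami differential that is $O(|\zeta|^2)$ at the ends. Solving a $\bar\partial$-equation, we find a $C^1$ vector field $V$ on the sphere, vanishing at $q_1,q_2,q_3$, such that $\dot X=u\nu+dX(V)$ preserves the conformal structure. Then $\dot X$ is harmonic, and $2\partial\dot X$ is tangent to the null cone along $\Phi$. By the orders of its poles, it comes from a variation of $(P_1,P_2,q)$ with $\dot q=-V(q_4)$. The $\dot R_j$ are real because $\dot X$ is single valued. Boundedness of $u$ gives $\langle\dot v_j,\nu_j\rangle=\langle\dot R_j,\nu_j\rangle=0$. Then $\langle\dot R_j,v_j\rangle=-\langle R_j,\dot v_j\rangle=0$, so $\dot R_j=0$. If $d\Psi$ is invertible, $\dot X$ is constant. This proves the claim.

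The Jorge--Meeks surface $(P_1,P_2,q)=(1,z^3,-i)$ has Gauss map $z^3$, whose nullity is $3$ (see \cite{mr}). So $\Psi$ is dominant. Therefore every $(R_j)_j$ outside a proper algebraic subset has a preimage at which $d\Psi$ is invertible and the open conditions above hold. The real points outside this subset are dense among the real points. Finally, $(R_j)_j\mapsto(R_j^\perp)_j$ is a submersion from the real balanced quadruples in general position onto the quadruples of planes in general position. We let $\cO$ be the set of quadruples of planes obtained from real points of this kind.
\end{proof}

\section{Gluing minimal surfaces along trees}\label{sec:glue}

We use a small parameter $\delta>0$ and put
$$\e=\delta^2,\qquad r=\delta^{3/2},\qquad \ell=\log(1/\delta).$$

\subsection{Networks}

\begin{definition}\label{def:triple}
An {\em admissible triple} $(S,\Omega,V)$ consists of a closed connected surface $S$, a compact smooth region $\Omega\subset S$ (possibly disconnected), and a smooth function $V$. We require that $H$ and $V$ be supported in the interior of $\Omega$, that $S'=\overline{S\setminus\Omega}$ be nondegenerate, and that $L-V$ be invertible on $S$.
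\end{definition}

Fix a family of anchors, a compact family of admissible triples, a compact family of four-noids, an integer $k_0$, and a small $c_0>0$. All constants below depend only on these data. They are locally uniform in the metric, since only finitely many of its derivatives are used. Statements involving $o(1)$ refer to $\delta\to0$ and are uniform in the network.

\begin{definition}
A {\em network} is a finite rooted tree of closed surfaces, called {\em sheets}. They are connected by {\em joints}. Each joint consists of four marked points: an {\em outgoing} point on a sheet, and the {\em incoming} points of three of its children. Every sheet other than the root has exactly one incoming point. There are two kinds of sheets.
\begin{itemize}
\item Anchors. Their marked points are $4c_0$-separated, and their children are anchors.
\item {\em Pinned sheets}, which come from the admissible triples. Their outgoing points are $\delta/4$-separated, $3\delta$-dense in $\Omega$, and at distance at least $\delta/2$ from $S'$. The incoming point is at distance at least $4c_0$ from $\Omega$. Each branch of the tree contains at most $k_0$ pinned sheets.
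\end{itemize}
A joint $e$ also has a center $J_e\in N$, a four-noid $\cN_e\subset T_{J_e}N$, and a size $t_e$ with $\e/C\le|t_e|\le C\e$. Its points $p$ correspond to the ends of $\cN_e$, whose data we call $\nu_p,a_p,b_p$. In normal coordinates at $J_e$ we require that $p=O(\e\ell)$ and that the normal of the sheet at $p$ be $\nu_p+O(\e\ell)$. We put $z_p=\langle p,\nu_p\rangle$ and $\tau_p=t_ea_p$.
\end{definition}

On a sheet, $s$ denotes the distance to the marked point under discussion, and $\rho$ is the minimum of $1$ and the distance to the nearest marked point. We write $f=O^*(\eta)$ if $\rho^k|\nabla^kf|\le C\eta$ for $k\le4$.

A {\em potential} is a function $u$ on the sheets, smooth off the marked points, such that:
\begin{itemize}
\item[(P1)] $u=O^*(\e\ell)$ and $\rho^2(H+Lu)=O^*(\e\delta^{1/2})$ on $\{\rho\ge r/4\}$;
\item[(P2)] at each marked point, $u-\tau_p\log s$ has a limit $c_p=O(\e\ell)$, and $u=\tau_p\log s+c_p+O^*(\e\delta^{1/2}\ell)$ for $r/4\le s\le8r$.
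\end{itemize}
The {\em mismatch} at a joint is
\begin{equation}\label{eq:mis}
m_e=\sum_{p\in e}a_p(z_p+c_p)+t_e\log|t_e|-t_e\sum_{p\in e}a_pb_p .
\end{equation}
It vanishes exactly when there is a vector $y_e$ with
\begin{equation}\label{eq:ye}
z_p+c_p=t_e(b_p-a_p\log|t_e|)+\langle y_e,\nu_p\rangle\qquad\text{for all }p\in e .
\end{equation}
By \eqref{eq:end}, this says that the ends of $t_e\cN_e+y_e$ fit the graph of $u$.

\begin{theorem}[The Gluing Theorem]\label{th:glue}
Consider a network with a potential such that $m_e=O(\e)$ for all $e$. If $\delta$ is small, there is a closed connected minimal surface which, over the part $\{\rho\ge5r\}$ of each sheet, is the graph of a function $u^*$ with $|u^*|+\rho|\nabla u^*|\le C\e\ell$. For fixed $\delta$, the surfaces so obtained form a family of anchors.
\end{theorem}

\subsection{A linear model}

Put $R_p=\delta/10$ if $p$ is an outgoing point of a pinned sheet, and $R_p=c_0$ otherwise. Let $\chi$ be a cut-off function equal to $1$ near $0$ and supported in $[0,1)$. Set
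$$\zeta_p=\chi(s/R_p)\log(s/R_p),\qquad \Lambda_p=\log(R_p/\e).$$
We consider functions $w=v+\sum\beta_p\zeta_p$ on the sheets, with $v\in W^{2,1.01}$, and write $\alpha_p=v(p)-\Lambda_p\beta_p$. Thus $w$ is asymptotic to $\alpha_p+\beta_p\log(s/\e)$ at $p$.

\begin{lemma}\label{lem:model}
Suppose that $Lw=2\pi\sum\beta_p\delta_p+f$, and that for some numbers $\sigma_e$ and $\eta$,
$$|f|\le\eta\Big(1+\frac{\delta^{1/20}}{\rho(r+\rho)}\Big),\qquad|\ell\beta_p-a_p\sigma_e|\le\eta\ \ (p\in e),\qquad\Big|\sum_{p\in e}a_p\alpha_p\Big|\le\eta .$$
If $\delta$ is small, then $\sup|v|+\max|\sigma_e|\le C\eta$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence with $\delta\to0$, $\eta\to0$ and $\sup|v|+\max|\sigma_e|=1$. Then $\beta_p=O(1/\ell)$, and
\begin{equation}\label{eq:spring}
\sum_{p\in e}a_pv(p)=\mu_e\sigma_e+o(1),\qquad\mu_e:=\sum_{p\in e}a_p^2\Lambda_p/\ell\in[1/2,3].
\end{equation}
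So it is enough to show that $v\to0$ uniformly. Note that
\begin{equation}\label{eq:small}
\big\|\delta^{1/20}/(\rho(r+\rho))\big\|_{L^{1.01}}\le C\delta^{1/50}
\end{equation}
on unit balls of anchors and on $\delta$-balls of pinned sheets.

On an anchor, $Lv\to0$ in the norm of \eqref{eq:anchor}, so $v\to0$. We treat the pinned sheets by induction, starting from the leaves. Let $S$ be one of them, and assume that $v\to0$ on its children. By \eqref{eq:spring}, at its outgoing points
$$\ell\beta_p=(a_p^2/\mu_e)\,v(p)+o(1).$$
Near these points $Lv=f+2\pi\sum\beta_p\psi_p$, where $\psi_p=\delta_p-L\zeta_p/2\pi$. The function $\psi_p$ is supported in $B(p,\delta/10)$, has integral $1+o(1)$, and is bounded by $C(\delta^{-2}+|\log s|)$.

Rescale by the factor $1/(\delta\sqrt\ell)$ about arbitrary points of $\Omega$. The rescaled Laplacian of $v$ is locally bounded in $L^{1.01}$, and the contribution of $f$ tends to zero by \eqref{eq:small}. So a subsequence converges locally uniformly to a bounded solution of $\Delta v=Wv$ on $\R^2$. Here $W\ge0$ is bounded. Since the outgoing points are $3\delta$-dense in $\Omega$, $W$ has a positive lower bound on a half-plane. Then $v^2$ is bounded and subharmonic on $\R^2$, hence constant, and therefore zero. Thus $\sup_\Omega|v|\to0$.

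On $S'$ let $d$ be the distance to $\partial S'$. We have $|Lv|\le o(1)\,d^{1/20-2}$, up to a term near the incoming point that is $o(1)$ in $L^{1.01}$. The function $d^{1/20}$ is a barrier near $\partial S'$, and $S'$ is nondegenerate. Hence $\sup_{S'}|v|\le C\sup_{\partial S'}|v|+o(1)\to0$.
\end{proof}

The lemma allows us to remove the mismatch. For given numbers $h_e$ consider the system
$$Lw=2\pi\sum\beta_p\delta_p,\qquad\ell\beta_p=a_p\sigma_e,\qquad\sum_{p\in e}a_p\alpha_p=h_e .$$
It is Fredholm of index zero and injective, so it has a unique solution. Replace $u$ by $u+w$, and $t_e$ by $t_e'=t_e+\sigma_e/\ell$. If $h=O(\e)$, then $u+w$ is a potential for the new sizes, by Lemma \ref{lem:model} and interior estimates. The new mismatch is
$$m_e+h_e+F_e(t'_e)-F_e(t_e),\qquad F_e(t)=t\log(|t|/\e)-t\sum_{p\in e}a_pb_p .$$
Since $F_e'=O(1)$ and $|t_e'-t_e|\le C\max|h|/\ell$, the contraction principle gives $h=O(\e)$ for which it vanishes. {\em From now on we assume that $m_e=0$ for all $e$.}

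\subsection{Proof of the Gluing Theorem}

Let $y_e=O(\e\ell)$ be given by \eqref{eq:ye}, and move the origin of the coordinates at $J_e$ to $y_e$. For $p\in e$ and $r\le|x|\le2r$, the graph of $u$ and the corresponding end of $t_e\cN_e$ are both graphs over $\nu_p^\perp$. By \eqref{eq:end} and (P2), they differ by $O^*(\e\delta^{1/2}\ell)$. We interpolate between them with a cut-off function and obtain a closed connected surface $M$.

Extend $\rho$ to the four-noids as $\e$ plus the distance to the origin, which is consistent up to bounded factors. Then $M$ has bounded geometry at scale $\rho$. Let $\|\cdot\|_k$ be the supremum of the local $C^{k,1/2}$-norms at this scale. By scaling, for $w,w'$ small compared with $\e$,
\begin{equation}\label{eq:Q}
\rho^2|Q(w)-Q(w')|\le C\rho^{-1}(\|w\|_2+\|w'\|_2)\,\|w-w'\|_2 .
\end{equation}
The same holds for the local H\"older norm of the left side, and only the local norms of $w,w'$ are needed on the right.

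On the graph of $u$, (P1) gives $\rho^2H_M=O(\e\delta^{1/2}+\e^2\ell^2/r)$. On the four-noids $\rho^2H_M=O(r^3)$, and on the transition annuli $\rho^2H_M=O(\e\delta^{1/2}\ell)$. The scaled derivatives obey the same bounds. Therefore
\begin{equation}\label{eq:error}
\|\rho^2H_M\|_0\le\e\delta^{2/5}.
\end{equation}

The next lemma reduces the Jacobi equation on $M$ to the linear model.

\begin{lemma}\label{lem:reduce}
Let $w$ be a function on $M$ with $\|w\|_2\le C$ and $Lw=f+f_1$, where
$$|f|\le C,\qquad\rho^2|f_1|\le C\delta^{1/10}+o(1)\,\e/(\ell\rho).$$
Then there are numbers $\sigma_e=O(1)$ and a function $\tilde w=v+\sum\beta_p\zeta_p$ on the sheets, equal to $w$ on $\{\rho\ge4r\}$, such that
$$\Big|L\tilde w-2\pi\sum\beta_p\delta_p-f\mathbf 1_{\{\rho\ge4r\}}\Big|\le\frac{C\delta^{1/12}}{\rho(r+\rho)},$$
$$\ell\beta_p=a_p\sigma_e+o(1),\qquad\sum_{p\in e}a_p\alpha_p=o(1).$$
Moreover, $\sup_M|w|\le C(\sup|v|+\max|\sigma_e|)+o(1)$.
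\end{lemma}
\begin{proof}
Fix $p\in e$. For $C\e\le|x|\le\delta/C$, the corresponding part of $M$ is a graph over $\nu_p^\perp$ of slope $O(\e/|x|+\delta^{1/2}\ell)$. In the cylindrical coordinates $(T,\theta)$, with $T=\log(|x|/\e)\in[C,\ell-C]$, we get
$$|w_{TT}+w_{\theta\theta}|\le C(e^{-T}+\delta^{1/10}).$$
Integrate this for the mean value in $\theta$, and use the decay of the other Fourier modes away from the ends of the cylinder. We find $\alpha_p=O(1)$ and $\beta_p=O(1/\ell)$ such that, in the $C^1$-norm,
\begin{equation}\label{eq:neck}
w=\alpha_p+\beta_pT+O\big(e^{-T/2}+e^{-(\ell-T)/2}+\delta^{1/10}\ell^2\big).
\end{equation}
Where $|x|$ is comparable with $r$ we have $T=\ell/2+O(1)$, and the error is $O(\delta^{1/11})$.

Rescale the joint by $1/t_e$. Along subsequences, $w$ converges on compact sets to a bounded Jacobi field of a four-noid, that is, to some $\langle y,\nu\rangle$. By \eqref{eq:neck}, $\alpha_p\to\langle y,\nu_p\rangle$. This gives $\sum a_p\alpha_p=o(1)$. It also gives $|w|\le C\max_p(|\alpha_p|+\ell|\beta_p|)+o(1)$ on the part $|x|\le5r$ of the joint.

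Next apply Green's formula to $w$ and $\langle y,\nu\rangle$, for any unit vector $y$, on the part $|x|\le r/2$ of the four-noid. The interior term is $O(\delta^{1/10}\ell)+o(1/\ell)$. The boundary term is $2\pi\sum\beta_p\langle y,\nu_p\rangle+O(\delta^{1/11})$. Hence $\sum\beta_p\nu_p=o(1/\ell)$, which means that $\ell\beta_p=a_p\sigma_e+o(1)$ for some $\sigma_e=O(1)$.

Finally put $\tilde w=\alpha_p+\beta_p\log(s/\e)$ for $s\le3r$, put $\tilde w=w$ for $s\ge4r$, and interpolate in between. On $\{\rho\ge3r\}$ the scaled Jacobi operators of $M$ and of the sheet differ by $O(\e\ell/r)$. For $s\le3r$ we have $L\tilde w=2\pi\beta_p\delta_p+O(1+|\log s|)$. With \eqref{eq:neck}, these facts give the remaining estimates.
\end{proof}

Let $\omega=\rho^2+\delta^{1/10}+\e/(\ell\rho)$. For small $\delta$ we claim that
\begin{equation}\label{eq:linear}
\|w\|_2\le C\,\|\rho^2Lw/\omega\|_0\qquad\text{on }M.
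\end{equation}
If not, Schauder estimates give a sequence with $\sup|w|=1$, $\|w\|_2\le C$ and $\|\rho^2Lw/\omega\|_0\to0$. By Lemma \ref{lem:reduce}, the hypotheses of Lemma \ref{lem:model} hold with $\eta=o(1)$. Then $v$ and the $\sigma_e$ tend to zero, and so does $\sup|w|$, a contradiction.

Thus $L$ is invertible on $M$. By \eqref{eq:Q}, \eqref{eq:error} and \eqref{eq:linear}, the map $w\mapsto-L^{-1}(H_M+Q(w))$ is a contraction of the ball
\begin{equation}\label{eq:ball}
\|w\|_2\le C\e\delta^{3/10},
\end{equation}
with Lipschitz constant $O(\ell\delta^{3/10})$. The graph $M^*$ of its fixed point is a minimal immersion. The Jacobi operator of $M^*$ differs from that of $M$ by $O(\ell\delta^{3/10})$ in the norms of \eqref{eq:linear}, so it satisfies the same estimate. For fixed $\delta$ this estimate and elliptic regularity show that the surfaces $M^*$ form a family of anchors. Theorem \ref{th:glue} is proved.

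\section{Approximation by closed minimal surfaces}\label{sec:appr}

\subsection{Proof of the Approximation Criterion}

Define sets $\cV_k\subset\Gr(N)$, with projections $U_k\subset N$, starting from $\cV_0$. The set $\cV_{k+1}$ is the union of $\cV_k$ and of the tangent planes, at interior points, of all compact connected minimal surfaces whose boundary is non-empty and contained in $U_k$.

\begin{lemma}\label{lem:double}
Let $\Sigma$ be a compact connected minimal surface with non-empty boundary contained in an open set $U$, and let $K\subset\Sigma\setminus\partial\Sigma$ be compact. There is an admissible triple $(S,\Omega,V)$ such that $\Omega$ is mapped into $U$ and $S'$ contains a neighborhood of $K$. Given $p\in K$, the triple belongs to a compact family of such triples whose tangent planes near $p$ fill a neighborhood of $T_p\Sigma$ in $\Gr(N)$.
\end{lemma}
\begin{proof}
Remove a thin collar so that $\Sigma$ is nondegenerate. Take two copies of $\Sigma$ and join them along the boundary, by a turn made inside $U$. This gives a closed surface $S$ which is minimal outside a thin annular region. Let $\Omega$ be a slightly larger region such that $S'$ is nondegenerate.

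Choose $V_0\ge0$, not identically zero and supported in the interior of $\Omega$. By unique continuation, $\int V_0\phi^2>0$ for all non-zero $\phi\in\ker L$. So $L-V$ is invertible when $V$ is a small positive multiple of $V_0$.

By duality and unique continuation, as in Lemma \ref{lem:control}(ii), the Jacobi fields of $\Sigma$ realize all $1$-jets at $p$. Since $\Sigma$ is nondegenerate, they integrate to families of minimal graphs over $\Sigma$. Doubling these graphs gives the last assertion.
\end{proof}

In particular, all $\cV_k$ and $U_k$ are open.

\begin{lemma}\label{lem:hull}
Under the hypotheses of Theorem III, $U_k=N$ for some $k$.
\end{lemma}
\begin{proof}
We may assume that $\Ric>0$, and it suffices to show that $U=\bigcup U_k$ equals $N$. We adapt Frankel's argument \cite{frankel}. Some anchor $T$ meets $U_0$. Removing from it a small disc in $U_0$, we see that $T\subset U_1$.

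Suppose that $U\ne N$. Let $z$ be a point of $N\setminus U$ nearest to $T$, and let $\gamma$ be a shortest geodesic from $T$ to $z$, of length $d$. Let $D$ be a small minimal disc through $z$ orthogonal to $\gamma$. For $E\in T_zD$, extended by parallel transport, vary $\gamma$ in the direction $E$ with ends on $T$ and $D$. The second variation of length is
$$-\int_\gamma\langle R(E,\gamma')\gamma',E\rangle+\langle \vec A_D(E,E),\gamma'\rangle-\langle\vec A_T(E,E),\gamma'\rangle .$$
This quadratic form has trace $-\int_\gamma\Ric(\gamma',\gamma')<0$. By solving Dirichlet problems on small discs, we can make the second fundamental form of $D$ at $z$ as close as we like to any traceless form. So we can make the quadratic form negative definite.

After shrinking $D$, we have $\dist(T,\cdot)<d$ on $\partial D$. Hence $\partial D\subset U_k$ for some $k$, and $z\in U_{k+1}$. This is a contradiction.
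\end{proof}

Now let $X:\Sigma\to N$ be given. Composing $X$ with an embedding of $\Sigma$ in its interior that is close to the identity, we may assume that $X$ extends beyond $\partial\Sigma$. Lemma \ref{lem:double} gives an admissible triple $(S,\Omega,V)$ with $\Sigma$ in the interior of $S'$. It will be the root of our network. By Lemma \ref{lem:hull}, $\Omega$ lies over some $U_k$.

\medskip\noindent{\em The compact families.} Let $x\in\Omega$. The fiber of $\cV_k$ over $x$ is open and non-empty, and $\cO$ is open, dense and rotation invariant. So there are three planes of $\cV_k$ at $x$ which, together with $T_xS$, form a quadruple in $\cO$. Each of them either lies in $\cV_0$, or has a neighborhood filled, as in Lemma \ref{lem:double}, by a compact family of triples whose regions $\Omega$ lie over $U_{k-1}$.

These choices work for all points near $x$, so finitely many of them suffice for $\Omega$. We repeat the procedure for the new compact families of triples. It stops after at most $k+1$ steps. This fixes the data of Section \ref{sec:glue}, independently of $\delta$.

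\medskip\noindent{\em The forces on a pinned sheet.} We build the network from the root downwards. Consider a pinned sheet whose incoming point $p_0$ and strength $\tau_{p_0}=O(\e)$ are already known; the root has none. Take a maximal $\delta$-separated set $\{x_i\}$ in $\{\dist(\cdot,S')\ge\delta\}$. Partition the support of $H$ into cells $C_i\subset B(x_i,\delta)$.

As outgoing points we take, for each $i$, the four points $(\pm\delta/4,0)$, $(0,\pm\delta/4)$ in normal coordinates at $x_i$. Choose numbers $\tau_p=O(\e)$ at these points so that the measure
$$\mu_i=2\pi\sum_p\tau_p\delta_p-H\mathbf 1_{C_i}\,dA$$
annihilates the affine functions of these coordinates. Adding a large multiple of $\e(1,1,-1,-1)$ preserves this property and makes $\e\le|\tau_p|\le C\e$. Define $u$ by
$$(L-V)u=\sum_i\mu_i+2\pi\tau_{p_0}\delta_{p_0}.$$

The Green's function of $L-V$ has a logarithmic singularity, and its second derivatives are $O(\dist^{-2})$. So $\mu_i$ contributes $O(\delta^4/D^2)$ to $u$ at distance $D\ge10\delta$ from $x_i$. At nearer points with $\rho\ge r/8$ it contributes $O(\e\ell)$. Summing over $i$, we get $|u|\le C\e\ell$ on $\{\rho\ge r/8\}$. Since $p_0$ is far from $\Omega$, we also get $c_{p_0}=O(\e)$.

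Interior estimates for $u-\tau_p\log s$ on $B(p,\delta/10)$ give (P2). Property (P1) follows because $H+Lu=Vu$ off the marked points, and $\rho\le3\delta$ on $\Omega$. On an anchor we take $u=\tau_{p_0}G(\cdot,p_0)$. By \eqref{eq:anchor} this satisfies (P1) and (P2), again with $c_{p_0}=O(\e)$.

\medskip\noindent{\em The joints.} At an outgoing point $p$ we put $J_e=p$, use the four-noid selected above, and set $t_e=\tau_p/a_p$. The other three planes of the quadruple lie in open sets in which our sheets have dense tangent planes. So we can prescribe the heights $z_{p'}=O(\e\ell)$ of the three incoming points up to an error $\e$, while keeping their normals within $O(\e\ell)$ of $\nu_{p'}$. The number $c_p$ is already known, and $c_{p'}=O(\e)$ whichever children we choose. Hence we can arrange that $m_e=O(\e)$ in \eqref{eq:mis}. We orient the children to agree with the four-noid, and continue.

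\medskip
Theorem \ref{th:glue} now gives closed connected minimal surfaces which, over a fixed neighborhood of $\Sigma$, are graphs of functions tending to zero in $C^1$ as $\delta\to0$. By elliptic regularity the convergence is smooth on $\Sigma$. This proves Theorem III.

\subsection{Metrics close to a hyperbolic one}

We use the following known fact \cite[Theorem 1.1]{alassal}, which builds on \cite{km} and on Seppi's curvature estimate \cite{seppi}. A closed hyperbolic three-manifold contains closed connected minimal surfaces $F_n$ with $\sup_{F_n}|A|\to0$ whose tangent planes equidistribute in $\Gr(N)$.

On a complete $g_0$-minimal surface $F$ with $|A|\le1/2$, the potential of $L$ is at most $-7/4$. So $L$ has a uniformly bounded inverse from $C^{0,1/2}$ to $C^{2,1/2}$. If $g$ is $C^3$-close to $g_0$, the contraction principle gives a unique small graph $F^g$ over $F$ that is $g$-minimal. Its Jacobi potential is at most $-1$. By the maximum principle, the $F_n^g$ with $n$ large form a family of anchors.

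By uniqueness, the assignment $F\mapsto F^g$ commutes with coverings and with pointed limits. Applied to totally geodesic planes, it defines a continuous map $\Phi:\Gr(N)\to\Gr(N)$ close to the identity. This map has degree one modulo $2$, so it is onto. Every $P\in\Gr(N)$ is a limit of tangent planes of the $F_n$, and then $\Phi(P)$ is a limit of tangent planes of the $F_n^g$. Theorem III applies with $\cV_0=\Gr(N)$, and Theorem II follows.

\section{Metrics of positive Ricci curvature}\label{sec:ric}

The proof of Theorem I has three phases.
\begin{enumerate}[(I)]
\item After a small change of the metric, we construct a circle of surfaces that are minimal up to an error of infinite order.
\item After a further change, four of them become minimal and pass through one point.
\item For an open set of nearby metrics, trees made of these four surfaces give anchors whose tangent planes are dense in an open set.
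\end{enumerate}

The first two phases prove the following statement.

\begin{proposition}\label{pro:four}
Every metric with $\Ric>0$ is a $C^\infty$-limit of metrics that admit four distinct, closed, connected, embedded minimal surfaces of positive genus with a common point.
\end{proposition}

\subsection{First phase: a circle of almost minimal surfaces}

By White \cite{white}, we may assume that all closed embedded minimal surfaces are nondegenerate, and more precisely that the metric is bumpy. By Zhou \cite{zhou}, a bumpy metric has infinitely many closed connected embedded two-sided minimal surfaces. Let $T_1,T_2$ be two of them. They intersect \cite{frankel}, and each separates $N$ because $H^1(N,\R)=0$.

They are tangent at finitely many points at most. By Lemma \ref{lem:control} and Sard's theorem, we may assume that they meet transversally along a curve $\Gamma$, and that the components of $T_i\setminus\Gamma$ are nondegenerate.

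Near a component of $\Gamma$ take coordinates $(\sigma,y_1,y_2)$ with $T_1=\{y_2=0\}$ and $T_2=\{y_1=0\}$. We require that $\sigma$ be arc length on $\Gamma$ and that the $\partial_{y_i}$ be normal to $\Gamma$. Give $\R^2_Y$ the metric of the normal plane at $\sigma$. In $\R^2_Y\times(\R/2\pi\Z)_Z$ consider Scherk's surface $\cS_\sigma$ with four wings parallel to the coordinate half-planes. In suitable orthonormal coordinates $(x_1,x_2)$ of $\R^2_Y$ it is
\begin{equation}\label{eq:scherk}
\cos^2\!\alpha\,\cosh\frac{x_1}{\cos\alpha}-\sin^2\!\alpha\,\cosh\frac{x_2}{\sin\alpha}=\cos Z,\qquad\alpha=\alpha(\sigma)\in(0,\pi/2).
\end{equation}
It is a four-punctured sphere whose Gauss map has degree one. Its bounded Jacobi fields are therefore the three components of $\nu$. The vertical component $\nu_Z$ decays exponentially on the wings.

We describe the wing on which $Y_1\to+\infty$; the others are treated alike. Fix a vector field $n$ transverse to the $\cS_\sigma$ and equal to $\partial_{Y_2}$ on this wing. A smooth function on $\bigcup_\sigma\cS_\sigma$ is {\em tame of degree $j$} if on each wing it is the sum of two terms. The first is a polynomial in $Y_1$ of degree at most $j$, with coefficients depending only on $\sigma$. The second decays exponentially with all its derivatives.

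\begin{claim}\label{cl:tame}
If $f$ is tame of degree $j\ge-1$, there are a tame function $w$ of degree $j+2$ and a function $\varpi(\sigma)$ such that $L(w\langle n,\nu\rangle)=f+\varpi\nu_Z$ on each $\cS_\sigma$. They are given by linear operators acting for each $\sigma$ separately.
\end{claim}
\begin{proof}
Integrating the polynomial parts twice, we reduce to an exponentially decaying $f$. Subtracting the images under $L$ of functions that are linear on the wings, we make $f$ orthogonal to the horizontal components of $\nu$. We choose $\varpi$ to make it orthogonal to $\nu_Z$. The equation now has a bounded solution on the compactified sphere, and this solution tends exponentially to a constant on each wing.
\end{proof}

Let $\mu(\sigma)>0$ be smooth, let $\lambda>0$ be small, and put $m=\lambda\mu$. For a phase $\varphi$ we substitute
$$Y=y/m(\sigma),\qquad Z=\varphi+\int_0^\sigma d\sigma/m .$$
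The graph over $\bigcup_\sigma\cS_\sigma$ of a function $w$, in the direction $n$, then defines a surface $T_\varphi$ near $\Gamma$. Its mean curvature is $\mathcal H(w)/m$, where $\mathcal H$ is a differential operator independent of $\varphi$. It is obtained by replacing
$$\partial_y\ \text{ by }\ m^{-1}\partial_Y,\qquad\partial_\sigma\ \text{ by }\ m^{-1}\partial_Z+\partial_\sigma-(\mu'/\mu)\,Y\!\cdot\partial_Y .$$
Thus $\mathcal H$ has a formal expansion in $\lambda$ with coefficients polynomial in $Y$. Its leading term is the Euclidean mean curvature for fixed $\sigma$.

\begin{claim}\label{cl:formal}
There are formal series $\mu=\sum_{k\ge0}\lambda^k\mu_k$ and $w=\sum_{k\ge1}\lambda^kw_k$, with $\mu_0>0$ and $w_k$ tame of degree $k$, such that $\mathcal H(w)=0$.
\end{claim}
\begin{proof}
First let $\mu$ be arbitrary. We solve $\mathcal H(w)=\varpi\nu_Z$ order by order, where $\varpi$ is a formal series depending only on $\sigma$. Suppose that $w_1,\dots,w_{k-1}$ have been found. Up to decaying terms, the wing is then a graph $y_2=\lambda U$, where $U$ is a polynomial in $(y_1,\lambda)$ with coefficients smooth in $\sigma$. Since $T_1$ is minimal, this graph has $\mathcal H=\lambda^2\cdot(\text{a smooth function of }\sigma,y_1,\lambda)$. So the coefficient of $\lambda^k$ in $\mathcal H$ is tame of degree $k-2$, and Claim \ref{cl:tame} provides $w_k$. Each $w_k(\sigma,\cdot)$ depends on a finite jet of $\mu$ at $\sigma$.

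To remove $\varpi$ we use a conservation law. Write the family $T_\varphi$ locally as $F(\cdot,\varphi)=0$, with normal $\nu=\nabla F/|\nabla F|$. If $\delta_0$ is the Dirac distribution, then
$$\mathrm{div}\big(\delta_0(F)F_\varphi\,\nu\big)=\delta_0(F)F_\varphi\,\mathrm{div}\,\nu+\partial_\varphi\big(\delta_0(F)|\nabla F|\big).$$
Multiply by a test function $b(\sigma)$ and integrate in space and over one period of $\varphi$. If $\xi$ is the normal velocity of the family, we obtain
$$\int d\varphi\int_{T_\varphi}b\,H\xi=\pm\int d\varphi\int_{T_\varphi}b'\,\xi\,\langle\nu,\nabla\sigma\rangle .$$
Here $\xi=-m(\nu_Z+O(\lambda))$ and $\langle\nu,\nabla\sigma\rangle=\nu_Z+O(\lambda)$. All coefficients of $\xi$ decay exponentially, because the polynomial parts do not depend on $Z$. So the identity makes sense for formal series. With $c(\sigma)=\int_{\cS_\sigma}\nu_Z^2>0$, it reads
$$m\,\varpi\,\big(c+O(\lambda)\big)=\pm\lambda^2\,\partial_\sigma I,\qquad I=\mu^2c+\lambda I_1+\lambda^2I_2+\cdots,$$
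where each $I_k$ depends on $\sigma$ and on a finite jet of $\mu$. The equation $I=1$ determines $\mu_0=c^{-1/2}$ and then all the $\mu_k$ recursively. For this choice $\varpi=0$.
\end{proof}

We sum these series by Borel's lemma. The polynomial parts are summed as Taylor series in $(y_1,\lambda)$, giving smooth functions $U(\sigma,y_1,\lambda)$. The remaining parts are summed as series in $\lambda$. We cut off the decaying parts between $|y|=\lambda^{1/2}$ and $|y|=2\lambda^{1/2}$, and we cut off $\lambda U$ at a fixed distance from $\Gamma$.

The surface closes up when $\int d\sigma/m\in2\pi\Z$, the integral being over the component of $\Gamma$. This holds for a sequence of values $\lambda\to0$ whose consecutive ratios tend to $1$. Different components of $\Gamma$ are independent, and we use comparable values of $\lambda$ on them.

We obtain closed connected embedded surfaces $T_\varphi$ of large genus. They are two-sided, since they separate the two colors of the chessboard coloring of $N\setminus(T_1\cup T_2)$. They all coincide outside $\{|y|\le2\lambda^{1/2}\}$.

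Write $O(\lambda^\infty)$ for a quantity that is $O(\lambda^k)$, with all its derivatives, for every $k$. On $\{|y|\le4\lambda^{1/2}\}$ the mean curvature of $T_\varphi$ is $O(\lambda^\infty)$. On the wings outside $\{|y|\le2\lambda^{1/2}\}$ it equals $\lambda E$, where $E$ is smooth in the point and in $\lambda$, and vanishes to infinite order at $y=\lambda=0$.

We cancel this error for $|y|\ge4\lambda^{1/2}$ by a conformal factor $e^{2f}$. The function $f$ vanishes on the wings, has the required normal derivative there, and is supported in thin sectors about the wings within $\{|y|\ge3\lambda^{1/2}\}$. The derivatives of the cut-offs cost only negative powers of $|y|$. By the flatness of $E$, we have $f=O(\lambda)$ in every $C^k$-norm. So the metrics $g_\lambda=e^{2f}g$ converge smoothly to $g$, and {\em every $T_\varphi$ has mean curvature $O(\lambda^\infty)$ for $g_\lambda$.}

\subsection{Second phase: four minimal surfaces through a point}

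Fix four distinct phases, close to each other, and call the corresponding surfaces $F_1,\dots,F_4$. By \eqref{eq:scherk}, a Scherk surface meets its vertical translate by $\psi$ only along the levels $Z\equiv\psi/2$ modulo $\pi$. For small $\psi$ these are regular levels of $Z$, because the critical levels are $Z=\pm2\alpha$. So, in the coordinates of $F_i$, the other three surfaces come close to the part $\{|Y|\le R+2\}$ of $F_i$ only near finitely many regular levels $Z=Z_0$.

Let $K_i\subset F_i$ be obtained from $\{|Y|\le R+2\}$ by removing the strips $|Z-Z_0|<\eta$ and rounding the corners. The constants $R$ and $\eta$ are fixed below. The set $K_i$ is at distance at least $c\lambda$ from the other three surfaces. Put $D_i=\overline{F_i\setminus K_i}$ and $\varrho=\lambda+\dist(\cdot,\Gamma)$.

\begin{claim}\label{cl:dir}
If $w=0$ on $\partial D_i$ and $|Lw|\le\varrho^{-3/2}$, then $|w|\le C\varrho^{1/2}$, with $C$ independent of $\lambda$.
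\end{claim}
\begin{proof}
We have $|A|\le C(1+\lambda^{-1}e^{-c\varrho/\lambda})$. So on a wing, $\Theta=|y_1|^{1/2}$ satisfies $L\Theta\le-c\varrho^{-3/2}$ where $|Y|\ge R$ and $\varrho\le\varrho_0$, provided that $R$ is large and $\varrho_0$ is small. Extend $\Theta$ to $\{|Y|\le R\}$ as $\lambda^{1/2}$ times a positive function on the Scherk surfaces. There $L\Theta\le C\lambda^{-3/2}$.

On each strip, subtract $B\lambda^{1/2}\chi(Y)(Z-Z_0)^2$, where $\chi=1$ for $|Y|\le R$ and $\chi=0$ for $|Y|\ge R+1$. First take $B$ large and then $\eta$ small. The result is comparable with $\varrho^{1/2}$ and satisfies $L\Theta\le-c\varrho^{-3/2}$ on all of $D_i\cap\{\varrho\le\varrho_0\}$.

The maximum principle gives $|w|\le C(1+\sup_{\varrho=\varrho_0}|w|)\varrho^{1/2}$ on this set. If $\sup|w|$ were unbounded as $\lambda\to0$, normalizing would produce a non-zero Jacobi field on $(T_1\cup T_2)\setminus\Gamma$ that vanishes on $\Gamma$. This has been excluded.
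\end{proof}

Let $\Xi$ be a smooth vector field on $N$ that equals the unit normal along $T_1$, and put $w_0=\langle\Xi,\nu\rangle$ on $F_i$. Then $|Lw_0|\le C(1+|A|)\le C\varrho^{-3/2}$. By Claim \ref{cl:dir}, the Jacobi field $w_1$ on $D_i$ with the boundary values of $w_0$ satisfies $|w_1-w_0|\le C\varrho^{1/2}$. Choose a point $z$ on the common wing near $T_1$, at a small fixed distance from $\Gamma$. Then $|w_1(z)|\ge1/2$ for all four surfaces.

Claim \ref{cl:dir} and Schauder estimates bound the inverse of $L$ on $D_i$ by a power of $1/\lambda$. Let $n_0$ be large and $|s|\le\lambda^{n_0}$. The contraction principle gives a minimal graph over $D_i$ with boundary values $sw_0$. Its height at $z$ is
$$sw_1(z)+O(s^2\lambda^{-C})+O(\lambda^\infty).$$
This vanishes for some $s=O(\lambda^\infty)$. For that value the whole graph function is $O(\lambda^\infty)$, and we extend it over $K_i$ with the same bound.

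The four new surfaces are embedded and pass through $z$. The mean curvature of the $i$-th one is $O(\lambda^\infty)$ and is supported over $K_i$. The sets $K_i$ are $c\lambda$-far from the other surfaces. So we can cancel all four errors by one conformal factor that is $O(\lambda^\infty)$-close to $1$. This proves Proposition \ref{pro:four}.

\subsection{Third phase: a dense family of anchors}

Let $F_1,\dots,F_4$ and $z$ be given by Proposition \ref{pro:four}. Choose connected cyclic covers $\tilde F_1,\tilde F_2$ of $F_1,F_2$ of degree four, and label the points over $z$ by $0,1,2,3\in\Z/4$. Applying both parts of Lemma \ref{lem:control}, we reach a nearby metric $g_*$ such that:
\begin{itemize}
\item the surfaces $F_j$ and the two covers are nondegenerate;
\item the Green's functions of the covers do not vanish at any pair of distinct labeled points;
\item the $F_j$ pass through $z$, and their tangent planes there form a quadruple in $\cO$.
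\end{itemize}

For $g$ near $g_*$ the surfaces persist. The surfaces $F_2,F_3,F_4$ meet at a point $J$ near $z$, and $F_1$ passes at a signed distance $z_1$ from $J$. We keep the labels for the lifts of the points nearest to $J$. Let $\cN\subset T_JN$ be a four-noid for the four tangent planes, orient the $F_j$ accordingly, and put $d=a_1z_1$. The condition $d\ne0$ is open. By Lemma \ref{lem:control}(ii), it holds for metrics arbitrarily close to $g_*$. So Theorem I follows from Theorem III and the next result.

\begin{proposition}\label{pro:blender}
If $g$ is close to $g_*$ and $d\neq0$, there is a family of anchors whose tangent planes are dense in a non-empty open subset of $\Gr(N)$.
\end{proposition}

Define $\e=\delta^2$ by $\e\log(1/\e)=|d|$. Then $\delta\to0$ as $g\to g_*$.

\medskip\noindent{\em The trees.} All joints have center $J$ and four-noid $\cN$. Each joint connects copies of $\tilde F_1,\tilde F_2,F_3,F_4$, and the copies of $F_3,F_4$ are always leaves.

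The {\em skeleton} of depth $K$ is the following tree. Its root $B_0$ is a copy of $\tilde F_1$, with joints at the points $1,2,3$. These start three {\em branches}. Every other copy of $\tilde F_1$ or $\tilde F_2$ has incoming point $0$. If its depth is less than $K$, it has joints at $1$ and $3$. Thus the two covers alternate, and each branch has $2^{k-1}$ of them at depth $k$.

A {\em digit} is one more joint, with three leaves, placed at the point $2$ of a copy of $\tilde F_1$ whose depth is a positive multiple of $4$. We consider all trees made of a skeleton and any set of digits.

For given sizes $t_e$, use on each sheet the potential $u=\sum_p\tau_pG(\cdot,p)$. Write $G(p,p)$ for the regular part of $G$ at $p$. The equations $m_e=0$ become
\begin{equation}\label{eq:sizes}
d+t_e\log|t_e|-t_e\sum_{p\in e}a_pb_p+\sum_{p\in e}\sum_{p'}a_pG(p,p')\,\tau_{p'}=0,
\end{equation}
where $p'$ runs over the marked points on the sheet of $p$. By the contraction principle they have a solution with $t_e=\pm\e(1+O(1/\ell))$, the sign being that of $d$. Theorem \ref{th:glue} then gives a minimal surface for each tree, and these surfaces form a family of anchors.

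\medskip\noindent{\em The effect of a digit.} By symmetry of $G$ and invariance under deck transformations, $G(0,1)=G(0,3)$ on each cover. Let $\kappa_i\neq0$ be the value of $\frac12a_1a_2G(0,1)$ on $\tilde F_i$. For a sheet $B$, let $B^\circ$ be $B$ minus the discs of radius $c_0$ about its four labeled points.

\begin{claim}\label{cl:digit}
Add a digit at depth $k$ to any of our trees, in the branch that starts at $q\in B_0$. Then the graph function over $B_0^\circ$ changes, in the $C^1$-norm, by
$$c_*\,\e\,(\kappa_1\kappa_2)^{k/2}\,\ell^{-k}\,(1+o(1))^k\,\big(G(\cdot,q)+o(1)\big).$$
The constant $c_*\ne0$ does not depend on the tree, the branch or $k$, and it is bounded away from $0$ and $\infty$. The terms $o(1)$ are uniform.
\end{claim}
\begin{proof}
Let $B_0,\dots,B_k$ be the path to the digit. Let $p_j$ be the incoming point of $B_j$, and let $q_j\in B_j$ be the outgoing point that leads to the digit.

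Subtract the equations \eqref{eq:sizes} for the two trees, and denote the changes by $\dot t_e$ and $\dot\tau_p$. At every old joint,
$$(2\ell+O(1))\,\dot t_e=\sum_{p\in e}\sum_{p'\ne p}a_pG(p,p')\,\dot\tau_{p'} .$$
At the digit, $\dot t_e=\pm\e(1+o(1))$. This system is diagonally dominant, so the changes decay by a factor $O(1/\ell)$ from each joint to the next. For the first two steps it gives
\begin{equation}\label{eq:step}
\dot\tau_{q_{j-1}}=\frac{a_1a_2\,G(p_j,q_j)}{2\ell}\,\dot\tau_{q_j}\,(1+o(1)),\qquad j=k,\,k-1 .
\end{equation}
We cannot follow the whole path in this way, because these changes soon become smaller than the error \eqref{eq:ball}. From $B_{k-2}$ on we compare the exact surfaces.

Let $M$ be the approximate surface of the old tree. Let $M^+$ be what remains of $M$ after deleting the disc of radius $c_0/2$ about $q_{k-2}$ and everything attached through it. On $M^+$ the sizes change by $O(\e/\ell^3)$, while the vectors $y_e$ and the potentials (on $\{\rho\ge r/4\}$) change by $O(\e/\ell^2)$. By \eqref{eq:ball}, the two minimal surfaces are therefore graphs over $M^+$ of functions of norm $O(\e/\ell^2)$. By \eqref{eq:Q}, the difference $W$ of these functions satisfies
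\begin{equation}\label{eq:W}
\rho^2|LW|\le\frac C\ell\cdot\frac{\e}{\ell\rho}\,\|W\|_{2,\mathrm{loc}},
\end{equation}
and likewise in H\"older norms. Say that $W$ has {\em amplitude $\beta$ on $B_j$} if $W=\beta(G(\cdot,q_j)+o(1))$ in $C^{2,1/2}(B_j^\circ)$. It has amplitude $\dot\tau_{q_{k-2}}$ on $B_{k-2}$.

Suppose that $W$ has amplitude $\beta$ on $B_j$, where $1\le j\le k-2$. Let $\chi$ be a cut-off function on $M$ which passes from $0$ to $1$ on the annulus $c_0<s<2c_0$ about $q_j$, and which vanishes on everything attached through $q_j$. Put $w=\chi W/\beta$. By \eqref{eq:linear} and \eqref{eq:W}, $\|w\|_2\le C$. So Lemma \ref{lem:reduce} applies, with $f=L(\chi G(\cdot,q_j))+o(1)$ supported in that annulus.

All sheets are anchors and all $\beta_p$ are $O(1/\ell)$. Hence \eqref{eq:anchor} gives $v=\chi G(\cdot,q_j)+o(1)$ on $B_j$, and $v=o(1)$ on every other sheet. Now use the relation \eqref{eq:spring}, in which $\mu_e=2+o(1)$. At the joint of $p_j$ it gives $\sigma_e=\frac12a_{p_j}G(p_j,q_j)+o(1)$. At the other joints of $B_{j-1}$ it gives $\sigma_e=o(1)$.

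On $B_{j-1}$ we have $L\tilde w=2\pi\sum\beta_p\delta_p$ up to an error that, by \eqref{eq:small}, is a positive power of $\delta$ in $L^{1.01}$. Therefore $W$ has amplitude
$$\frac{a_1a_2\,G(p_j,q_j)}{2\ell}\,\beta\,(1+o(1))$$
on $B_{j-1}$. The error in the shape of $W$ on $B_{j-1}^\circ$ is produced afresh at this step, so it does not accumulate. Thus the factor in \eqref{eq:step} is valid at every step of the path, and the claim follows.
\end{proof}

\begin{claim}\label{cl:jets}
The functions $G_i=G(\cdot,i)$, $i=1,2,3$, have independent $1$-jets at some unlabeled point $x_0\in B_0$.
\end{claim}
\begin{proof}
Near the point $3$ we have $G_1\ne0$, and the determinant of the three jets is $G_1^3\,d(G_2/G_1)\wedge d(G_3/G_1)$. The function $G_2/G_1$ is not constant, by unique continuation. It solves an elliptic equation with no term of order zero. So its first non-constant Taylor term is a homogeneous harmonic polynomial $P$. The leading term of the determinant is a non-zero multiple of $dP\wedge d\log s$, which does not vanish identically.
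\end{proof}

We choose $x_0$ for the metric $g_*$, and then $c_0$ so small that $x_0$ is interior to $B_0^\circ$.

\medskip\noindent{\em Filling an open set.} Fix $g$ close to $g_*$, and let $x$ be near $x_0$. Use the jets of $\mathrm{sign}(c_*)G_i$ at $x$ as a basis $e_1,e_2,e_3$ of the space of $1$-jets. Put $\theta_k=|c_*|\e|\kappa_1\kappa_2|^{k/2}\ell^{-k}$. Since $4$ divides $k$, a digit of depth $k$ in the $i$-th branch changes the jet of the surface at $x$ by
$$a\,(e_i+o(1)),\qquad 0.9^k\theta_k\le a\le1.1^k\theta_k .$$

For $y\in\R^3$ let $\bar y$ be the mean of its coordinates, and consider the cone
$$\mathcal K=\{y:\ |y-\bar y(1,1,1)|\le\bar y/100\}.$$
Let $y\in\mathcal K$ with $\bar y\ge10^4a$, and let $y_i$ be its largest coordinate. Then $y-a(e_i+o(1))\in\mathcal K$. This is clear if the deviation $|y-\bar y(1,1,1)|$ is at most $\bar y/200$. Otherwise the deviation decreases by at least $a/4$, while $\bar y$ decreases by $a(1/3+o(1))$.

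Put $h_k=1.5^k\theta_k$, which tends to zero. There is a multiple $k_1$ of $4$ such that, for all $k\ge k_1$,
$$10^4\cdot1.1^k\theta_k\le h_{k+4},\qquad\frac{4h_k}{0.9^k\theta_k}<2^{k-1}.$$
Start with the skeleton of depth $K$. Take a target jet which differs from the jet of the corresponding surface by some $y\in\mathcal K$ with $\bar y\le h_{k_1}$. For $k=k_1,k_1+4,\dots$ up to $K$, add digits of depth $k$ one at a time, always in the branch of the largest coordinate of the remaining error. Stop when the mean of the error is at most $h_{k+4}$. The first inequality keeps the error in $\mathcal K$. The second shows that no branch runs out of digits. The final error tends to zero as $K\to\infty$.

Along a subsequence, the graph functions of the skeletons converge in $C^1$ near $x_0$ to a function $u_\infty$. So the jets of our anchors are dense in the set of all jets $j^1_xu_\infty+y$, where $x$ is near $x_0$, $y$ is interior to $\mathcal K$, and $\bar y<h_{k_1}$. This is a non-empty open set of $1$-jets of graphs over $B_0$, hence it defines a non-empty open subset of $\Gr(N)$. Proposition \ref{pro:blender} and Theorem I are proved.

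\begin{remark}
Positivity of the Ricci curvature was used only to find the intersecting, separating surfaces $T_1,T_2$, and in Lemma \ref{lem:hull}. For other metrics, stable minimal surfaces may stop the growth of the sets $U_k$. We do not know whether the Runge property holds for a generic metric on every closed three-manifold, nor whether it holds for every metric.
\end{remark}

\end{document}
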